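\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fC}{\mathfrak C}\newcommand{\fs}{\mathfrak s}
\newcommand{\na}{\nabla}\newcommand{\la}{\lambda}
\newcommand{\be}{\beta}\newcommand{\ep}{\epsilon}
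\DeclareMathOperator{\stab}{stab}\DeclareMathOperator{\Attr}{Attr}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pt}{pt}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\title[Wall-crossings and quantum monodromy]{Wall-crossings of $K$-theory stable bases and quantum monodromy of symplectic resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a conical symplectic resolution with a Hamiltonian torus action having finitely many fixed points. We prove that the quantum connection of $X$ is rational, and that its singularities are exactly the walls of the $K$-theory stable bases. We then show that the monodromy around a wall factors into the two wall-crossing matrices for opposite chambers and an explicit diagonal matrix. This extends work of Su, Zhao and Zhong on the Springer resolution, and proves for all such $X$ the relation between wall-crossing and monodromy conjectured by Bezrukavnikov and Okounkov. As an application, we compare the stable bases of two resolutions of the same cone.
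\end{abstract}
\maketitle

\section{Introduction}

The stable bases of Maulik and Okounkov \cite{MO} connect the geometry of a symplectic resolution $X$ with its quantum cohomology and its quantizations. In $K$-theory \cite{OS}, such a basis depends on a chamber for a torus $A$ acting on $X$ and on a slope in $\Pic(X)_\R$. It jumps when the slope crosses certain hyperplanes, and the jumps are recorded by the wall-crossing matrices.

For the Springer resolution these matrices were determined by Su, Zhao and Zhong \cite{SZZ}, and again by Koncki and Weber \cite{KW}. The main theorem of \cite{SZZ} says that the affine braid group, acting through the affine Hecke algebra, carries the stable basis of one alcove to that of the next, up to relabelling and scalars. By \cite{BMO} this action is the monodromy of the quantum connection. Bezrukavnikov and Okounkov conjectured that wall-crossing and monodromy agree for every symplectic resolution \cite{O15,O18}.

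The other cases known to us are treated one family at a time. Bezrukavnikov and Okounkov have announced a proof for Nakajima varieties and have considered further series, see \cite{BO} and \cite[\S3.2]{O18}. Smirnov \cite{Sm} computed the monodromy for the Hilbert scheme of points in $\C^2$, and Zhu \cite{Zh} for quiver varieties of affine type $A$, both by degenerating the quantum difference equation. For the Hilbert scheme, Dobrovolska, Gorsky and Smirnov \cite[Theorem 1.1]{DGS} found the Gauss decomposition of the monodromy around a wall.

In this paper we treat all conical symplectic resolutions for which $X^A$ is finite, which is the setting in which stable envelopes give a basis indexed by fixed points. We use no presentation of $X$ as a quotient, no algebra action, and no prior formula for the quantum product. Examples include $T^*(G/P)$ in all types, Slodowy varieties attached to nilpotents regular in a Levi subalgebra, and symplectic resolutions of slices in affine Grassmannians.

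We state the results with a minimum of notation; the definitions are in \S\ref{sec:rec}. Put $\Lambda=\Pic(X)$ and $T=A\times\C^*$. We write the quantum connection on $\Lambda_\C$, with $z^\be=e^{2\pi i(\zeta,\be)}$, and base all loops in the convex set $\cU^+$ where $\im\zeta$ is ample. The $\widehat\Gamma$-integral structure attaches a flat section $\fs(E)$ to each $E\in K_T(X)$, so the monodromy acts on localized $K$-theory.

\begin{thm}\label{thm:A}
The quantum connection of $X$ is rational in $z$. Its poles are logarithmic, and they form the complexification of a locally finite, $\Lambda$-periodic arrangement $\cH$ of rational hyperplanes in $\Lambda_\R$, none of which meets $\cU^+$. In the cohomological stable basis, the residue along $H\in\cH$ is $\hbar\Omega_H$ for a real symmetric matrix $\Omega_H$. The $K$-theory stable basis is constant on each alcove of $\cH$ and changes across every wall.
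\end{thm}

Let $S^\na_\pm$ be the stable bases for an alcove $\na$ and two opposite chambers, and let $q=e^{2\pi i\hbar}$. The following is our main result.

\begin{thm}\label{thm:B}
Let $\na,\na'$ be adjacent alcoves separated by $H$, with $\na'$ on the side towards which ample classes point. Define the wall-crossing matrices by $S_\pm^\na=S_\pm^{\na'}R_\pm$. Consider the loop which leaves $\cU^+$ through $\na$, passes under $H$, and returns through $\na'$. In the basis $S^\na_+$ its monodromy is
\[
M=R_+^{-1}R_-^{-1}D,\qquad D=\diag\big(q^{-(\Omega_H)_{pp}}\big)_{p\in X^A}.
\]
The matrix $D$ commutes with $R_\pm$, and its entries are characters of $T$. The operator $M$ preserves the lattice of $K$-theory classes supported on the attracting set.
\end{thm}

These loops generate the fundamental group of the complement of $\cH_\C$ \cite{Sa}, and translation by $\Lambda$ acts by tensoring with line bundles. So the wall-crossing matrices, together with the factors $D$, give the whole monodromy representation. Conversely, $R_\pm$ are read off from the Gauss decomposition of $M$.

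For the Springer resolution, $M$ is the square of a braid generator, and \cite[Theorem 1.1]{SZZ} describes the generator itself. In general the role of the generators is played by paths between different resolutions.

\begin{thm}\label{thm:C}
Let $X'$ be another projective symplectic resolution of the same cone, or $X$ itself twisted by an element of the Namikawa Weyl group. Identify Picard groups and fixed points as in \S\ref{sec:flop}. Then the quantum connections of $X$ and $X'$ agree up to a scalar gauge transformation. Continuation through an alcove $\na$ takes $\fs(S_p^\na)$ to a combination of those $\fs'(S_r'^{\,\na})$ for which every line bundle has the same $A$-weight at $r$ as at $p$. In particular, if line bundles separate the fixed points, as on $T^*(G/P)$, it takes stable basis to stable basis up to scalars.
\end{thm}

For $X=T^*(G/B)$, Theorem \ref{thm:C} and \cite{BMO} give back \cite[Theorem 1.1]{SZZ}, apart from the values of the scalars. We do not treat non-isolated fixed loci. Nor do we treat the other half of the Bezrukavnikov--Okounkov conjecture, the categorification in positive characteristic, which \cite{SZZ} establishes for the Springer resolution.

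Several ideas below come from earlier work. Transport along rays of fixed slope is part of the picture in \cite{O15,O18}, and identifying monodromy from its poles and growth is the method of \cite{AO}. Shift operators were used to prove periodicity of monodromy in \cite{OP2}, and were paired with opposite stable envelopes in \cite{MO,CCCL}. The $\widehat\Gamma$-integral structure, including its orbifold form, is due to Iritani \cite{I09}. Our main tools are a cancellation of poles at \emph{fractional} cocharacters, and a description of the stable basis by the growth of flat sections.

\subsection*{Organization of the paper}
In \S\ref{sec:rec} we fix conventions. In \S\ref{sec:poles} we prove the cancellation of poles. In \S\ref{sec:sing} we deduce that the connection is rational and that its monodromy is periodic. In \S\ref{sec:asym} we find the asymptotics of the flat sections attached to a stable basis. Theorems \ref{thm:A} and \ref{thm:B} are proved in \S\ref{sec:mono}, and Theorem \ref{thm:C} in \S\ref{sec:flop}. The Appendix works out $T^*\PP^1$.

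\section{Recollection of stable bases and the quantum connection}\label{sec:rec}

\subsection{Notations}
Let $X$ be a smooth connected complex symplectic variety of dimension $2n$ such that $\pi:X\to X_0=\Spec\C[X]$ is projective and birational. A torus $T=A\times\C^*$ acts on $X$. The factor $A$ preserves the symplectic form, and $X^A$ is finite. The factor $\C^*$ scales the form nontrivially and contracts $X_0$ to a point $0$.

Weights of $T$ are linear functions of $\xi\in\Lie T$. The tangent weights at a fixed point come in pairs $w,\hbar-w$, which defines $\hbar$. We regard $H^*_T(\pt)$ as the polynomials in $\xi$, and $K_T(\pt)$ as the integral span of the functions $e^{2\pi iw}$. For a representation $V$ with weights $w$, put
\[
e(V)=\prod w,\qquad \hat e(V)=\prod 2i\sin\pi w .
\]
We linearize the line bundles in $\Lambda=\Pic(X)=H^2(X,\Z)$ additively, and view curve classes as elements of $\Lambda^*$.

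Fix a chamber $\fC$. It splits $T_pX$ into attracting and repelling parts $N_p^+\oplus N_p^-$, each of dimension $n$. The relations $r\in\overline{\Attr(p)}$ generate a partial order $r\preceq p$, which is reversed for $-\fC$. Let $X^\pm$ be the union of the attracting sets for $\pm\fC$. These are closed, they are preimages of subsets of $X_0$, and $X^+\cap X^-=\pi^{-1}(0)$ is projective.

\subsection{Stable bases}
The cohomological stable basis $\stab_+(p)\in H_T^{2n}(X)$ is supported on $\bigcup_{r\preceq p}\Attr(r)$. It satisfies $\stab_+(p)|_p=e(N_p^-)$, and its other restrictions to fixed points are divisible by $\hbar$. The basis $\stab_-$ for $-\fC$ is dual to it under the localization pairing $\langle\ ,\ \rangle$. See \cite[\S\S3.3, 3.7, 4.4]{MO}.

Call $s\in\Lambda_\R$ generic if it lies on no rational affine hyperplane, and write $\deg_A$ for the Newton polytope with respect to $A$.

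\begin{defn}\label{def:stab}
For generic $s$, the $K$-theory stable basis consists of the unique classes $S_p^s\in(\det N_p^-)^{1/2}K_T(X)$ such that
\begin{itemize}
\item[(i)] $S^s_p$ is supported on $\bigcup_{r\preceq p}\Attr(r)$;
\item[(ii)] $S_p^s|_p=\hat e(N_p^-)$;
\item[(iii)] $\deg_A S_p^s|_r\subset\deg_A\hat e(N_r^-)+s|_r-s|_p$ for $r\prec p$.
\end{itemize}
\end{defn}

Given a polarization $T^{1/2}$, the class of slope $\mathcal L$ in \cite{OS,SZZ} is $\pm(\det T^{1/2}_p)^{-1/2}S_p^s$ with $s=\mathcal L-\frac12\det T^{1/2}$, and it exists by \cite{O21}. If $\dim A=1$, no polarization is needed. One starts from $\cO_{\overline{\Attr(p)}}$ and subtracts multiples of the $\cO_{\overline{\Attr(r)}}$ in decreasing order, using division with remainder by $\hat e(N_r^-)$, whose extreme coefficients are units. If $\dim A>1$ and $X$ has no polarization, we assume that the bases exist, or else replace $A$ by a generic one-parameter subgroup.

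Up to the factors $(\det N_p^-)^{1/2}$, the $S^s_p$ form a $K_T(\pt)$-basis of the classes supported on $X^+$. We write $S^s=S_+^s$ for the matrix $(S^s_p|_r)_{r,p}$, and $S^s_-$ for its analogue for $-\fC$.

\subsection{The quantum connection}
Flat sections satisfy $\partial_\la y=-2\pi i\,\la\star y$ for $\la\in\Lambda$, where
\[
\la\star{}=\la\cup{}+\hbar\sum_{\be\ne0}(\la,\be)z^\be L_\be .
\]
Here $L_\be$ is given by a rational cycle of dimension $2n$ in $X\times_{X_0}X$, the push-forward of the reduced virtual class. It is self-adjoint and $L_\be1=0$ \cite{BMO}, \cite[Ch.~7]{MO}. Let $\cA_\la$ be the matrix of $\la\star$ in the basis $\stab_+$. We use the following facts.

\begin{itemize}
\item[(Q1)] The matrix of $\la\cup$ is $\diag(\la|_p)+\hbar C_\la$, where $C_\la$ is constant and $(C_\la)_{rp}=0$ unless $r\prec p$.
\item[(Q2)] The matrix of $L_\be$ is constant, rational and symmetric, and it is the same in the basis $\stab_-$.
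\item[(Q3)] If $r\neq p$ and $(L_\be)_{rp}\ne0$, then $r$ and $p$ are comparable. Moreover, for every cocharacter $\sigma\in\fC$, the class $\be$ is proportional to $\la\mapsto(\la|_p-\la|_r)(\sigma)$.
\end{itemize}

Indeed, the matrix entries in (Q1) and (Q2) are integrals with support in $\pi^{-1}(0)$, so they are polynomials, of degree $1$ and $0$ respectively. At $\hbar=0$ we have $\stab_+(p)=(-1)^n\stab_-(p)=[p]/e(N^+_p)$, which gives the remaining assertions. Fact (Q3) is the theorem that only unbroken chains of orbits contribute to the off-diagonal entries of $L_\be$ \cite[\S3.8]{OP1}, \cite[\S7.3]{MO}.

The fundamental solution is $\Psi e^{-2\pi i\zeta}$, where $\Psi=\sum_\be z^\be\Psi_\be$, $\Psi_0=1$, and
\[
\langle\Psi_\be\phi,\eta\rangle=\int_{[\overline M_{0,2}(X,\be)]^{vir}}\frac{\ev_1^*\eta\cdot\ev_2^*\phi}{-1-\psi_2}\qquad(\be\neq0).
\]
Put $\widehat\Gamma|_p=\prod_{w\in T_pX}\Gamma(1+w)$, and let $\mathbf 1_p=[p]/e(T_pX)$. Following \cite{I09}, define
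\[
\fs(E)=\sum_p e^{-2\pi i\zeta|_p}\,\widehat\Gamma|_p\,E|_p\,\Psi\mathbf 1_p .
\]
Then $\fs(E\otimes\la)(\zeta+\la)=\fs(E)(\zeta)$. Convergence is proved in Lemma \ref{lem:conv}. The monodromy $M$ of a loop is defined by requiring that $\fs(E)$ continue to $\fs(ME)$.

\subsection{Restriction to a cocharacter}\label{sec:rankone}
Let $\sigma\in\fC$ be a cocharacter divisible by $2$. The stable bases for $A$ restrict to the stable bases for $\sigma$, and the matrices $L_\be$ do not depend on $\sigma$. Our theorems assert properties of the $L_\be$ and identities between analytic functions of $\xi$. Such an identity holds as soon as it holds near $\hbar=0$ on all the planes $\C\sigma\oplus\Lie\C^*$. \emph{So from now on $A=\C^*$, acting through $\sigma$}, and we use coordinates $\xi=(x,\hbar)$. The entries of $S^s_\pm$ are $1$-periodic in $x$.

Define $\mu_p\in\Lambda^*$ by $\mu_p(\la)=\la|_p(\sigma)$, and put $\mu=\diag(\mu_p)$. If $r\prec p$, then $\mu_p-\mu_r$ is positive on the ample cone. The sets $I_m=\{p\mid\mu_p=m\}$ are called blocks. For a matrix $Z$, let $Z^0$ be its block-diagonal part, and put
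\[
Z^{[\zeta]}=e^{-2\pi ix\mu(\zeta)}\,Z\,e^{2\pi ix\mu(\zeta)} .
\]
By (Q1)--(Q3), we have $\cA_\la=x\mu(\la)+\cB_\la$, where $\cB$ does not depend on $x$, is proportional to $\hbar$, and has $\cB^0$ diagonal.

Fix an ample $\theta\in\Lambda$ on which distinct $\mu_p$ take distinct values. Fix an integer $\ell>0$ divisible by all nonzero $(\mu_p-\mu_r)(\theta)$ and by all $w(\sigma)$, for $w$ a tangent weight. Flatness gives the recursion
\begin{equation}\label{eq:rec}
\big((\theta,\be)+\ad(\theta\cup)\big)\Psi_\be=-\hbar\sum_{\be'\ne0}(\theta,\be')L_{\be'}\Psi_{\be-\be'} .
\end{equation}

Define unipotent matrices by $J_{rp}=\stab_+(p)|_r/e(N_r^-)$ and $U^s_{rp}=S_p^s|_r/\hat e(N_r^-)$. Let $Y^s$ be the matrix whose columns are the $\fs(S_p^s)$ in the basis $\stab_+$. By the reflection formula for $\Gamma$,
\begin{equation}\label{eq:Y}
Y^s=\Psi J^{-1}\diag\big(e^{-2\pi i\zeta|_p}\gamma_p\big)\,U^s,\qquad
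\gamma_p=(2\pi i)^n\prod_{w\in N_p^+}\frac{\Gamma(1+w)}{\Gamma(1+w-\hbar)} .
\end{equation}
Condition (iii) of Definition \ref{def:stab} says that
\begin{equation}\label{eq:window}
(U^s)^{[s]}\ \text{ is bounded as }\im x\to\pm\infty .
\end{equation}

\section{Cancellation of poles}\label{sec:poles}

The individual terms of $\fs(E)$ have poles on lines that meet $\hbar=0$ at rational values of $x$. In this section we show that, if $E$ is supported on $X^+$, the poles with $x\ge0$ cancel.

\begin{prop}\label{prop:poles}
Let $x_0\geq0$ be rational and $d\in\Lambda^*_\Q$. Suppose that $E\in K_T(X)$ is supported on $X^+$ and $\eta\in H_T^*(X)$ is supported on $X^-$. Then the finite sum
\begin{equation}\label{eq:group}
\sum_{(p,\be):\ \be-x_0\mu_p=d}z^\be e^{-2\pi i\zeta|_p}\,\widehat\Gamma|_p\,E|_p\,\langle\Psi_\be\mathbf 1_p,\eta\rangle
\end{equation}
is holomorphic at $\xi_0=(x_0,0)$.
\end{prop}

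\begin{proof}
\emph{Step 1.} Write $x_0=m/k$ with $k\ge2$, not necessarily in lowest terms. Consider the $X$-bundle
\[
\cX=\big[(\C^2\setminus0)\times X/\C^*\big]\longrightarrow\cC=\PP(1,k),
\]
where $c\cdot(v_0,v_1,y)=(cv_0,c^kv_1,\sigma(c)^{-m}y)$. The chart $v_0=1$ is $\C_v\times X$. The chart $v_1=1$ has coordinates $(\tau,\tilde y)$ modulo the $k$-th roots of unity, with $v=\tau^{-k}$ and $y=\sigma(\tau)^m\tilde y$. The only orbifold point of $\cC$ is $\infty=\{\tau=0\}$.

Let $\widetilde T=T\times\C^*_u$ act, the new factor scaling $v_1$ with weight $-u$. It acts on the fibre over $0$ through $\xi$, and on the fibre over $\infty$ through $\xi-u\xi_0$. Let $\mathbb G\subset\widetilde T$ be the one-dimensional subtorus tangent to $(\xi_0,1)$. In the second chart it scales $\tau$ and fixes $\tilde y$.

Consider genus zero twisted stable maps to $\cX$ \cite{AGV} with one ordinary marking and one marking of order $k$ over $\infty$. We require degree one over $\cC$, and degree $d$ against the line bundles induced from $\Lambda$. Let $\cM_d$ be the open substack where the second marking lies on the horizontal component and this component maps isomorphically to $\cC$. There are then no vertical components over $\infty$. Evaluation at the second marking gives $\ev_\infty:\cM_d\to X^g$, where $g=\exp(2\pi i\xi_0)$. Let $\iota$ be the inclusion of the fibre over $0$. For $\phi\in H^*_T(X^g)$, define by $\widetilde T$-localization
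\[
I_d(\phi)=\int_{[\cM_d]^{vir}}\ev_0^*(\iota_*\eta)\cdot\ev_\infty^*\phi\ \Big|_{u=1}.
\]

\emph{Step 2.} We compute $I_d$ by virtual localization \cite{GP}. A $\widetilde T$-fixed map consists of the constant section at some $p\in X^A$, which has degree $-x_0\mu_p$, and a possibly empty tree of class $\be$ attached over $0$. The tree and its node contribute $e(T_pX)\langle\Psi_\be\mathbf 1_p,\eta\rangle$, because the tangent weight of $\cC$ at $0$ is $-u$. The section contributes the inverse Euler class of $H^\bullet(\cC,T_pX)$.

Consider a line in $T_pX$ of weight $w$. The monomial $v^j$ with values in this line has weight $w+ju$. It is regular at $0$ if $j\ge0$, and at $\infty$ if $j\le-w(\xi_0)$. These monomials compute $H^0$ and $H^1$, so at $u=1$
\[
\frac{w}{e(H^\bullet)}=\frac{\Gamma(1+w)}{\Gamma(1+w+\lfloor-w(\xi_0)\rfloor)} .
\]
Hence, up to a nonzero constant depending only on $k$,
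\begin{equation}\label{eq:Id}
I_d(\phi)=\sum_{\be-x_0\mu_p=d}\frac{\phi|_p(\xi-\xi_0)\ \widehat\Gamma|_p\ \langle\Psi_\be\mathbf 1_p,\eta\rangle}{\prod_{w\in T_pX}\Gamma(1+w+\lfloor-w(\xi_0)\rfloor)} .
\end{equation}

\emph{Step 3.} We claim that $I_d(\phi)$ is regular at $\xi_0$ if $\phi$ is supported on $X^g\cap X^+$. The integrand, capped with the virtual class, is a Borel--Moore class on
\[
\cZ=\ev_0^{-1}(\iota X^-)\cap\ev_\infty^{-1}(X^+).
\]
By the localization theorem, it comes from $\cZ^{\mathbb G}$ after we invert polynomials that do not vanish at $(\xi_0,1)$. So it suffices to show that $\cZ^{\mathbb G}$ is proper.

The horizontal component of a map in $\cZ^{\mathbb G}$ has $\tilde y$ constant, with $\tilde y\in X^g\cap X^+$. In the first chart it is $v\mapsto\sigma(v)^{-x_0}\tilde y$. If $x_0>0$, regularity at $v=0$ forces $\tilde y\in X^-$. If $x_0=0$, then $\pi(\tilde y)=\pi(\ev_0)$, and again $\tilde y\in X^-$. Thus $\pi(\tilde y)=0$, and the whole curve maps to the proper substack of $\cX$ with fibre $\pi^{-1}(0)$.

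It remains to see that the condition defining $\cM_d$ is closed among $\mathbb G$-fixed stable maps. The $\mathbb G$-weight of the cotangent line at the second marking is locally constant on the fixed locus. It is nonzero if the marking lies on the horizontal component. It is zero otherwise, because $\mathbb G$ fixes the fibre over $\infty$. This proves the claim.

\emph{Step 4.} Decompose $TX|_{X^g}=\bigoplus_{0\le f<1}T_f$, where $g$ acts on $T_f$ by $e^{-2\pi if}$. Let $\widehat\Gamma_g=\prod\Gamma(1-f+\delta)$, the product being over all $f$ and all equivariant Chern roots $\delta$ of $T_f$. This is a power series in the Chern classes, since $1-f>0$. Its restriction to $p$, evaluated at $\xi-\xi_0$, is the denominator in \eqref{eq:Id}.

Let $\ch_gE$ be the Chern character of $E|_{X^g}$, with Chern roots scaled by $2\pi i$ and each $g$-eigenspace weighted by its eigenvalue. It is supported on $X^g\cap X^+$, and $(\ch_gE)|_p(\xi-\xi_0)=E|_p(\xi)$. Take
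\[
\phi=e^{-2\pi i\zeta}\,\widehat\Gamma_g\,\ch_gE .
\]
For the pairs $(p,\be)$ in the sum, $z^\be e^{-2\pi i\zeta|_p(\xi)}=z^de^{-2\pi i\zeta|_p(\xi-\xi_0)}$. So \eqref{eq:group} is a constant multiple of $z^dI_d(\phi)$.

Equivariant cohomology with supports is finitely generated over $H_T^*(\pt)$. Hence $\phi$ is a finite combination of classes as in Step 3, with power series coefficients. Therefore the meromorphic function \eqref{eq:group} lies in the completed local ring at $\xi_0$, and it is holomorphic there.
\end{proof}

\section{The singularities of the quantum connection}\label{sec:sing}

In this section we expand Proposition \ref{prop:poles} to first order in $\hbar$, which determines the quantum product. We then prove that the monodromy is periodic in $x$.

\subsection{The formulas}
For $r\prec p$ and real $x_0$, put
\[
\rho^s_{rp}(x)=\partial_\hbar U^s_{rp}\big|_{\hbar=0},\qquad c_{rp}(x_0)=-\Res_{x=x_0}\rho^s_{rp} .
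\]
The function $c_{rp}$ is $1$-periodic and supported on $\frac1\ell\Z$.

\begin{thm}\label{thm:formula}
We have $U^s=1$ at $\hbar=0$. For $r\prec p$, the function $c_{rp}$ is even, takes rational values, and does not depend on $s$. With $\nu=\mu_p-\mu_r$,
\[
(\cA_\la)_{rp}=\hbar\,\nu(\la)\sum_{x_0\ge0}c_{rp}(x_0)z^{x_0\nu},\qquad
(\cA_\la)_{pr}=\hbar\,\nu(\la)\sum_{x_0>0}c_{rp}(x_0)z^{x_0\nu}.
\]
The other off-diagonal entries vanish. The diagonal entries are determined by \textup{(Q1)} and the equations $L_\be\mathbf v=0$, where $\mathbf v_p=\prod_{w\in N_p^-}w(\sigma)^{-1}$.
\end{thm}

\begin{proof}
The $(r,p)$ entry of $Y^s$ is $\langle\fs(S^s_p),\stab_-(r)\rangle$, so Proposition \ref{prop:poles} applies to it.

At $\hbar=0$ we have $\Psi=J=1$, and $Y^s=(2\pi i)^ne^{-2\pi ix\mu(\zeta)}U^s$. Thus $U^s|_{\hbar=0}$ has no poles with $x\geq0$. Being periodic, it is entire. For $r\prec p$ we have $\nu(s)\notin\Z$, so \eqref{eq:window} forces all Fourier coefficients of $U^s_{rp}|_{\hbar=0}$ to vanish.

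Fix $r\prec p$. By (Q3), $(L_\be)_{rp}$ vanishes unless $\be=x_0\nu$ with $x_0>0$. Put $\tilde c(x_0)=x_0(L_{x_0\nu})_{rp}$ for $x_0>0$, and define $\tilde c(0)\in\Q$ by $J_{rp}=-\hbar\tilde c(0)/x+O(\hbar^2)$. The matrix of $\la\cup$ is $J^{-1}\diag(\la|_p)J$, so $(C_\la)_{rp}=\nu(\la)\tilde c(0)$. By (Q1)--(Q3), the stated formulas for the off-diagonal entries hold with $\tilde c$ in place of $c_{rp}$.

By \eqref{eq:rec},
\[
(\Psi_{x_0\nu})_{rp}=\frac{\hbar\,\tilde c(x_0)}{x-x_0}+O(\hbar^2)\qquad(x_0>0).
\]
So by \eqref{eq:Y}, the coefficient of $\hbar$ in $(2\pi i)^{-n}Y^s_{rp}$ is
\[
e^{-2\pi ix\mu_p(\zeta)}\sum_{x_0\ge0}\frac{\tilde c(x_0)z^{x_0\nu}}{x-x_0}+e^{-2\pi ix\mu_r(\zeta)}\rho^s_{rp}(x).
\]
Apply Proposition \ref{prop:poles} with $d=-x_0\mu_r$. It says that the pole of the term indexed by $x_0$ cancels against the last term. Hence $c_{rp}(x_0)=\tilde c(x_0)$ for $x_0\ge0$. By periodicity, $c_{rp}$ is rational and independent of $s$.

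The dual classes $(-1)^n(S_p^s)^\vee$ satisfy Definition \ref{def:stab} for the slope $-s$. So $\rho^{-s}_{rp}(x)=-\rho^s_{rp}(-x)$, and $c_{rp}$ is even. Finally, $L_\be1=0$, and at $\hbar=0$ the coordinates of $1$ in the basis $\stab_+$ are $x^{-n}\mathbf v$.
\end{proof}

Summing the series gives
\begin{equation}\label{eq:rational}
\sum_{x_0\ge0}c_{rp}(x_0)z^{x_0\nu}=\frac{\sum_{0\le x_0<1}c_{rp}(x_0)e^{2\pi ix_0\nu(\zeta)}}{1-e^{2\pi i\nu(\zeta)}} .
\end{equation}
At a pole $\nu(\zeta)=j\in\Z$ the numerator is real, because $c_{rp}$ is even and periodic. Let $\cH$ be the set of real hyperplanes along whose complexifications $\cA$ has a pole. We obtain the following.

\begin{cor}\label{cor:rational}
The connection is rational in $z$. The arrangement $\cH$ is rational, locally finite and $\Lambda$-periodic, and there are no poles where $\im\zeta$ or $-\im\zeta$ is ample. Near a general point of $H=\{\alpha=0\}$, we have $2\pi i\cA=\hbar\Omega_H\,d\alpha/\alpha+(\text{regular})$, where $\Omega_H$ is real symmetric and $\Omega_H\mathbf v=0$. If $\na_0$ has compact closure in an alcove, then $\cB$ is bounded on $\na_0+i\Lambda_\R$.
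\end{cor}

Let $\mathcal D\subset\C$ be the complement of the open discs of radius $1/(3\ell)$ centred at the points of $\frac1\ell\Z$.

\begin{lem}\label{lem:conv}
If $\xi$ lies on none of the hyperplanes $j+\theta|_r-\theta|_p=0$ with $j\in\Z_{>0}$, then $\Psi$ converges for $\im\zeta$ deep in the ample cone, locally uniformly in $\xi$. For small $\hbar$ the convergence is absolute and uniform in $x\in\mathcal D$, and
\[
\Psi\longrightarrow\exp\Big(-\hbar\sum_\be z^\be L_\be^0\Big)\qquad\text{as }x\to\infty\text{ in }\mathcal D.
\]
\end{lem}

\begin{proof}
The operators on the left of \eqref{eq:rec} have inverses bounded independently of $\be$. For $x\in\mathcal D$, the operator $(\theta,\be)+x\ad\mu(\theta)$ is diagonal with eigenvalues of modulus at least $1/(3\ell)$. So for small $\hbar$ the bound is also independent of $x\in\mathcal D$. By Theorem \ref{thm:formula}, the matrices $(\theta,\be)L_\be$ are bounded and vanish outside finitely many rays. Hence \eqref{eq:rec} majorizes $\sum|z^\be|\,\|\Psi_\be\|$ by a geometric series.

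As $x\to\infty$, the entries of $\Psi_\be$ outside the diagonal blocks tend to zero. The remaining entries tend to the solution of \eqref{eq:rec} for the diagonal connection $\cB^0$. The limit formula follows by dominated convergence.
\end{proof}

\subsection{Periodicity of the monodromy}

\begin{prop}\label{prop:periodic}
The matrix of any monodromy operator in the basis of fixed points is $1$-periodic in $x$.
\end{prop}

\begin{proof}
Let $\cY(x)$ be the matrix of $\fs$, from restrictions at fixed points to the basis $\stab_+$. It suffices to prove that the shift operator $\mathbb S=\cY(x)\cY(x-1)^{-1}$ is single valued in $\zeta$.

The entries of $\mathbb S$ are generating series of two-point invariants of section classes in the bundle $\cX\to\PP^1$ with $k=m=1$, evaluated at $u=1$. The insertions are $\stab_-(r)$ over $0$ and $\stab_+(p)$ over $\infty$. See \cite[\S6]{BMO}, \cite[\S8.2]{MO} and \cite[\S3]{I17}.

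Embed $X_0$ equivariantly in a representation of $T$ on which $\C^*$ has no zero weight. The sections of the associated bundle on $\PP^1$ form a finite-dimensional representation $\mathsf V$ of $\widetilde T$ with no zero weight, and all the moduli spaces are proper over $\mathsf V$. Since $c_1(X)=0$, their virtual dimension does not depend on the class. Hence $P=e(\mathsf V)\mathbb S$ is a polynomial in $(x,\hbar)$, of degree at most some fixed $b$. It satisfies
\begin{equation}\label{eq:hom}
dP=-2\pi i\big(\cA(x)P-P\cA(x-1)\big).
\end{equation}

Let $\mathsf P$ be the space of germs of solutions of \eqref{eq:hom} that are polynomial in $(x,\hbar)$ of degree at most $b$. By interpolation from finitely many values of $(x,\hbar)$, this space is finite-dimensional and preserved by analytic continuation. Let $t$ be the monodromy on $\mathsf P$ of a small loop around $H\in\cH$.

The matrix $\Omega_H$ is diagonalizable, being real symmetric. So for fixed $x$ and small $\hbar$, the local monodromy of \eqref{eq:hom} is diagonalizable, with eigenvalues $q^{a-a'}$, where $a,a'$ are eigenvalues of $\Omega_H$. Since $\mathsf P$ embeds in a finite product of these solution spaces, $t$ is diagonalizable.

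An eigenvector of $t$ is nonzero at general $(x,\hbar)$. Its eigenvalue is therefore of the form $q^{a-a'}$ for all general small $\hbar$. As the eigenvalue does not depend on $\hbar$, it equals $1$. Thus $t=1$. Small loops around the hyperplanes generate the fundamental group, so $P$ is single valued.
\end{proof}

\section{Asymptotics of the stable basis}\label{sec:asym}

In this section $\hbar$ is small and fixed. We show that the flat section attached to $S^s_p$ has a single exponential growth rate on the whole tube $\na+i\Lambda_\R$ over the alcove $\na$ containing $s$. Put
\[
G(\zeta)=\exp\Big(-\hbar\sum_\be z^\be L_\be^0\Big)\diag\Big((2\pi i)^ne^{-2\pi i\zeta|_p(0,\hbar)}\prod_{w\in N_p^+}w(\sigma)^\hbar\Big).
\]
This is an invertible diagonal solution of $dG=-2\pi i\,\cB^0G$. We continue $Y^s$ and $G$ from $\cU^+$ to the tube.

\begin{thm}\label{thm:asym}
For each $\zeta\in\na+i\Lambda_\R$, the matrix
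\[
F^s(\zeta;x)=x^{-n\hbar}\,Y^s(\zeta;x)\,e^{2\pi ix\mu(\zeta)}
\]
is holomorphic for $\re x$ large. It tends to $G(\zeta)$ as $\re x\to+\infty$, uniformly in $\im x$. The $p$-th column of $Y^s$ lies in the subbundle $\cV_{\mu_p}$ of Lemma \ref{lem:split}.
\end{thm}

The lemma is the usual stability of exponential dichotomies (see \cite{Co}), applied to a flat connection.

\begin{lem}\label{lem:split}
Let $\na_0$ be a convex open set with compact closure in $\na$. For $\re x$ large, the trivial bundle on $\na_0+i\Lambda_\R$ is a direct sum of flat subbundles $\cV_m=(1+W)\C^{I_m}$. Here $W^0=0$, the matrix $W$ is holomorphic in $x$, and $\|W\|=O(1/\re x)$ uniformly. If $f$ takes values in $\C^{I_m}$, then $(1+W)e^{-2\pi ixm(\zeta)}f$ is flat if and only if
\begin{equation}\label{eq:f}
df=-2\pi i\,\big(\cB(1+W)\big)^0f .
\end{equation}
\end{lem}

\begin{proof}
On a line $\zeta+it\theta$ with $t\in\R$, the equation is $y'=(2\pi x\mu(\theta)+B)y$. Here $B=2\pi\cB_\theta$ is bounded, by Corollary \ref{cor:rational}. The substitution $1+W$ makes the equation block-diagonal when
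\[
W'-2\pi x[\mu(\theta),W]=B(1+W)-(1+W)\big(B(1+W)\big)^0 .
\]
Consider the operator on the left, acting on bounded functions of $t$ with $W^0=0$. Integrating each entry from $+\infty$ or from $-\infty$ gives an inverse of norm $O(1/\re x)$, holomorphic in $x$. The contraction principle then gives $W$ on each line.

A solution along the line lies in $\cV_m$ if and only if it is
\[
O\big(\exp(2\pi m(\theta)t\re x+C|t|)\big)\qquad\text{as }t\to\pm\infty,
\]
where $C$ depends only on the bound for $\cB$. Indeed, for $\re x$ large, a nonzero component in another $\cV_{m'}$ violates this at one of the two ends. For fixed $x$, the transport from $\zeta+it\theta$ to $\zeta'+it\theta$ is bounded uniformly in $t$, so it preserves this condition. Hence $\cV_m$ is flat. Projecting the flatness equation to $\C^{I_m}$ gives \eqref{eq:f}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asym}]
\emph{Step 1.} Let $O$ be a small open set on which $\re\zeta$ is close to $s$ and $\im\zeta$ is deep in the ample cone. We first prove the convergence for $\zeta\in O$. By \eqref{eq:Y},
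\[
F^s=\Psi J^{-1}\diag\big(e^{-2\pi i\zeta|_p(0,\hbar)}x^{-n\hbar}\gamma_p\big)\,(U^s)^{[\zeta]} .
\]
Let $\re x\to+\infty$ in $\mathcal D$. The limit of $\Psi$ is given by Lemma \ref{lem:conv}, we have $J\to1$, and Stirling's formula gives the limit of $x^{-n\hbar}\gamma_p$. Since $s$ is generic, \eqref{eq:window} persists for nearby slopes, so $(U^s)^{[\re\zeta]}$ is bounded on $\mathcal D$. Passing to $(U^s)^{[\zeta]}$ multiplies the entry with $r\prec p$ by $e^{-2\pi x(\mu_p-\mu_r)(\im\zeta)}$. Hence $(U^s)^{[\zeta]}\to1$, and $F^s\to G$ in $\mathcal D$.

Now consider one of the removed discs, with centre $x_0>0$. The terms of \eqref{eq:Y} have poles on lines in finitely many directions. Each such line either passes through a point of $\frac1\ell\Z\times\{0\}$, or has $\hbar$ constant and bounded away from $0$. As $\hbar$ is small, only lines through $(x_0,0)$ can meet the disc. By Proposition \ref{prop:poles}, the sums \eqref{eq:group} have no pole along these lines, so they are holomorphic in the disc. The series of these sums converges uniformly on the boundary circle. By the maximum principle, $F^s$ is holomorphic in the disc, and $F^s\to G$ also inside the discs.

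\emph{Step 2.} Choose $\na_0$ so that its tube contains $O$ and the given point. Write the $p$-th column of $x^{-n\hbar}Y^s$ as
\[
\sum_m(1+W)e^{-2\pi ixm(\zeta)}f_m(\zeta;x),
\]
where $f_m$ solves \eqref{eq:f}. Let $m\ne\mu_p$. By Step 1, $e^{2\pi ix(\mu_p-m)(\zeta)}f_m(\zeta;x)$ is bounded on a right half-plane for each $\zeta\in O$. The coefficients of \eqref{eq:f} are bounded independently of $x$, so the values of $f_m$ at two given points are comparable, uniformly in $x$.

Fix $\zeta_0\in O$ and put $\varphi(x)=e^{2\pi ix(\mu_p-m)(\zeta_0)}f_m(\zeta_0;x)$. Taking $\zeta=\zeta_0\pm\ep\theta$, we find that $\varphi(x)e^{\pm ibx}$ is bounded for some real $b\ne0$. Then $\varphi(x)\sin bx$ is a bounded holomorphic function on a half-plane that vanishes on a real arithmetic progression. By the Blaschke condition it is zero. Hence $f_m=0$, and the column lies in $\cV_{\mu_p}$.

Finally, as $\re x\to+\infty$, the coefficients of \eqref{eq:f} tend uniformly to those of the equation for $G$. So the convergence spreads from $\zeta_0$ to the whole tube.
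\end{proof}

\begin{cor}\label{cor:alcove}
The basis $S^s$ depends only on the alcove of $\cH$ containing $s$.
\end{cor}

\begin{proof}
Let $s,s'$ be generic points of one alcove, and write $S^s=S^{s'}R$. Then $R$ is unipotent, with $R_{rp}=0$ unless $r\preceq p$. On the other hand $Y^s=Y^{s'}R$, so $R$ is block-diagonal by Theorem \ref{thm:asym}. Since $r\prec p$ implies $\mu_r\ne\mu_p$, we get $R=1$.
\end{proof}

We now write $S^\na$, $U^\na$, $Y^\na$ and $F^\na$. By continuity of condition (iii), the matrix $(U^\na)^{[s]}$ is bounded as $\im x\to\pm\infty$ for every $s\in\na$. All of the above applies to $-\fC$, with $x$ and $\mu$ replaced by $-x$ and $-\mu$. This leaves the operation $Z\mapsto Z^{[\zeta]}$ unchanged, and by (Q2) it gives the same matrices $\Omega_H$.

\section{Wall-crossings and the monodromy}\label{sec:mono}

In this section we prove Theorem \ref{thm:B} and complete the proof of Theorem \ref{thm:A}. Put $\Omega=\Omega_H$, and let $s_0$ be a general point of the common face of $\na$ and $\na'$. For small $\ep>0$ we have $s_0-\ep\theta\in\na$ and $s_0+\ep\theta\in\na'$. Our loop is the counterclockwise rectangle with vertices $s_0\pm\ep\theta\pm i\theta$. Define matrices $Q_\pm$ by
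\[
M\,S_\pm^\na=S_\pm^{\na'}Q_\pm ,
\]
where $M$ is the monodromy operator. They are $1$-periodic in $x$, by Proposition \ref{prop:periodic}.

\begin{proof}[Proof of Theorem \ref{thm:B}]
\emph{Step 1. The matrices $Q_\pm^{[s_0]}$ and $R_\pm^{[s_0]}$ do not depend on $x$.} Put $\zeta_0=s_0-i\theta$ and $\zeta_\pm=\zeta_0\pm\ep\theta$. Let $\Pi$ be the transport along the bottom side, from $\zeta_-$ to $\zeta_+$. Then $\Pi\,Y^\na(\zeta_-)=Y^{\na'}(\zeta_+)Q_+$. With $\mathsf e=e^{2\pi i\ep x\mu(\theta)}$, this reads
\begin{equation}\label{eq:Q}
Q_+^{[\zeta_0]}=\mathsf e\,F^{\na'}(\zeta_+)^{-1}\,\Pi\,F^\na(\zeta_-)\,\mathsf e .
\end{equation}
By Theorem \ref{thm:asym}, $Q_+$ is holomorphic for $\re x$ large. Being periodic, it is entire.

Both $\mathsf e$ and $\Pi$ are $O(e^{C\ep|\im x|})$ with $C$ independent of $\ep$, since the real part of $x$ generates a unitary flow along this side. So $Q_+^{[s_0]}=O(e^{3C\ep|\im x|})$ on a vertical strip of width one. Thus the $j$-th Fourier coefficient of $(Q_+)_{rp}$ vanishes unless $2\pi|j+(\mu_p-\mu_r)(s_0)|\le3C\ep$. As $\ep$ is arbitrarily small, $Q_+^{[s_0]}$ is constant in $x$. The top side gives the same conclusion for $R_+$, and the opposite chamber gives it for $Q_-$ and $R_-$.

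\emph{Step 2. Triangularity.} Let $x\to+\infty$ along the real axis in \eqref{eq:Q}. Now $\mathsf e$ is diagonal and unitary. The matrix $\mathsf e\,\Pi\,\mathsf e$ is the transport, from $t=-\ep$ to $t=\ep$, of
\[
y'=-2\pi i\,e^{2\pi ixt\mu(\theta)}\,\cB_\theta(\zeta_0+t\theta)\,e^{-2\pi ixt\mu(\theta)}\,y .
\]
The coefficient matrix is bounded. By the Riemann--Lebesgue lemma, its integral over any subinterval tends to that of $-2\pi i\cB^0_\theta$, uniformly. So $\mathsf e\,\Pi\,\mathsf e$ tends to the transport of the diagonal connection $\cB^0$.

The two factors $F$ tend to the diagonal matrix $G$, continued down the two vertical sides. Hence $Q_+^{[\zeta_0]}$ tends to the monodromy of $G$ around the rectangle, which is $D$. On the other hand,
\[
(Q_+^{[\zeta_0]})_{rp}=(Q_+^{[s_0]})_{rp}\,e^{2\pi x(\mu_p-\mu_r)(\theta)} .
\]
By Step 1, we conclude that $Q_+^0=D$ and that $(Q_+)_{rp}=0$ if $\mu_r(\theta)<\mu_p(\theta)$.

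Order the blocks by increasing $\mu(\theta)$. Then $Q_+$ and $R_-$ are block lower triangular. In the same way, $Q_-$ and $R_+$ are block upper triangular. Also $R_\pm^0=1$.

\emph{Step 3. Comparison of the two chambers.} Put
\begin{equation}\label{eq:R}
\cR^\na=(S_-^\na)^{-1}S_+^\na=(U_-^\na)^{-1}\,\mathsf E\,U_+^\na,\qquad
\mathsf E=\diag\Big(\prod_{w\in N_p^+}\frac{\sin\pi(\hbar-w)}{\sin\pi w}\Big).
\end{equation}
The definition of $Q_\pm$ gives
\begin{equation}\label{eq:intertwine}
\cR^{\na'}Q_+=Q_-\cR^\na .
\end{equation}
As $\im x\to\pm\infty$, the matrix $\mathsf E$ tends to the scalar $(-q^{\pm1/2})^n$. Apply \eqref{eq:window} at the slopes $s_0\pm\ep\theta$. It shows that
\begin{align*}
(U_+^{\na'})^{[s_0]}\to1,\quad(U_-^{\na})^{[s_0]}\to1&\qquad\text{as }\im x\to-\infty,\\
(U_+^{\na})^{[s_0]}\to1,\quad(U_-^{\na'})^{[s_0]}\to1&\qquad\text{as }\im x\to+\infty .
\end{align*}

Recall that $U^\na_\pm=U_\pm^{\na'}R_\pm$. As $\im x\to-\infty$, the matrices $(\cR^\na)^{[s_0]}$ and $(\cR^{\na'})^{[s_0]}$ therefore tend to $R_+^{[s_0]}$ and $R_-^{[s_0]}$, times the same scalar. By \eqref{eq:intertwine} and Step 1,
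\[
R_-Q_+=Q_-R_+ .
\]
The left side is block lower triangular and the right side is block upper triangular. So both equal $Q_+^0=D$. Hence $Q_+=R_-^{-1}D$ and $Q_-=DR_+^{-1}$, and the matrix of the monodromy in the basis $S_+^\na$ is
\[
M=R_+^{-1}Q_+=R_+^{-1}R_-^{-1}D .
\]

The limit $\im x\to+\infty$ gives $R_+^{-1}Q_+=Q_-R_-^{-1}$ in the same way. That is, $D$ commutes with $R_+^{-1}R_-^{-1}$. By uniqueness of the Gauss decomposition, $D$ commutes with $R_+$ and $R_-$.

\emph{Step 4. Integrality.} At $\hbar=0$ we have $Y^\na=(2\pi i)^ne^{-2\pi ix\mu(\zeta)}$. Varying the connection to first order gives
\begin{equation}\label{eq:first}
M^{[s_0]}=1-2\pi i\hbar\,\Omega+O(\hbar^2).
\end{equation}
Let $I=\{p\mid\Omega_{pp}=c\}$ be nonempty. The matrices $R_\pm$ and $M$ commute with $D$, so they preserve $\C^I$. By \eqref{eq:first}, so does $\Omega$.

The eigenvalues of $M$ are $q^{-a}$, where $a$ runs over the eigenvalues of $\Omega$. By \eqref{eq:first}, those on $\C^I$ come from the eigenvalues of $\Omega$ on $\C^I$. These include $0$, because $\Omega\mathbf v=0$ and no coordinate of $\mathbf v$ vanishes. So the trace of $R_-R_+=DM^{-1}$ on $\C^I$ is a sum $\sum_aq^{a-c}$ containing the term $q^{-c}$.

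Since $\det N_p^+\det N_p^-=q^n$, the $(r,p)$ entries of both $R_+$ and $R_-$ lie in
\[
(\det N_p^-/\det N_r^-)^{1/2}K_T(\pt).
\]
So this trace lies in $K_T(\pt)$. Distinct exponentials are linearly independent, hence $q^{-c}$ is a character of $T$. The entries of $M$ and $M^{-1}$ therefore lie in the same cosets as those of $R_\pm$. This means that $M$ preserves the lattice of classes supported on $X^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Corollaries \ref{cor:rational} and \ref{cor:alcove}, it remains to show that $R_+\ne1$ for every wall. If $R_+=1$, then $M$ is block lower triangular with diagonal blocks given by $D$. By \eqref{eq:first}, the symmetric matrix $\Omega$ is then diagonal. Since $\Omega\mathbf v=0$, we get $\Omega=0$, contrary to $H\in\cH$.
\end{proof}

\section{Other resolutions and the Namikawa Weyl group}\label{sec:flop}

In this section we prove Theorem \ref{thm:C}. We use the following results of Namikawa \cite{Na1,Na2}; see also \cite[\S2]{BPW}. The universal Poisson deformation of $X$ is a topologically trivial $T$-equivariant family over $\Lambda_\C$. The torus $A$ acts trivially on the base, and the general fibre is affine. If $X'$ is a projective symplectic resolution of $X_0$, then the affinizations of the two families are isomorphic, over a linear isomorphism of the bases. The choices of such an isomorphism are permuted by the Namikawa Weyl group. We fix one, and we allow $X'=X$.

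Restrict both families to a general line through the origin. Away from the origin they are isomorphic, and the $A$-fixed loci are disjoint unions of sections. This identifies the Picard groups and the fixed points of $X$ and $X'$. The identification preserves the $A$-weights of tangent spaces and, for matching linearizations, the $\mu_p$.

Take the closure of the graph of the isomorphism. Its fibre over the origin is a $T$-invariant subscheme of $X\times_{X_0}X'$ of dimension $2n$. It defines operators $\Phi^H$ on cohomology and $\Phi^K$ on $K$-theory, which take classes supported on $X^\pm$ to classes supported on $X'^\pm$. Since the subscheme is an $A$-equivariant flat limit of graphs, at $\hbar=0$ both operators preserve the restrictions to fixed points.

\begin{proof}[Proof of Theorem \ref{thm:C}]
\emph{Step 1.} Theorem \ref{thm:formula} for the two chambers, together with \eqref{eq:R}, gives a formula that does not mention the ample cone. For any $r\ne p$, put $\nu=\mu_p-\mu_r$ and
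\[
\mathsf c_{rp}(x_0)=-(-1)^n\Res_{x=x_0}\partial_\hbar\cR^\na_{rp}\big|_{\hbar=0} .
\]
This is $c_{rp}$ if $r\prec p$, it is $c_{pr}$ if $p\prec r$, and it is zero otherwise. Then, as rational functions,
\begin{equation}\label{eq:uniform}
(\cA_\la)_{rp}=\hbar\,\nu(\la)\sum_{x_0\ge0}\mathsf c_{rp}(x_0)z^{x_0\nu}.
\end{equation}
For $p\prec r$ we have used that $\sum_{x_0\ge0}\mathsf c(x_0)z^{x_0\nu}=-\sum_{x_0>0}\mathsf c(x_0)z^{-x_0\nu}$ as rational functions, for any even periodic $\mathsf c$.

Let $\phi_\pm$ be the matrices of $\Phi^K$ with respect to stable bases of $X$ and $X'$ for $\pm\fC$. They are entire, because $\Phi^K$ respects supports. They equal $1$ at $\hbar=0$, by Theorem \ref{thm:formula}. We have $\cR'\phi_+=\phi_-\cR$, and $\cR=\cR'=(-1)^n$ at $\hbar=0$. So $\partial_\hbar(\cR'-\cR)|_{\hbar=0}$ is entire in $x$. By \eqref{eq:uniform}, the matrix $\cA-\cA'$ is diagonal.

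\emph{Step 2.} As in (Q2), the pairings $\langle\Phi^H\stab_+(p),\stab'_-(r)\rangle$ are constants. Setting $\hbar=0$ gives $\Phi^H\stab_+(p)=\stab_+'(p)$. For degree reasons, $\Phi^H1=1$ and $\Phi^H\la=\la+\hbar\kappa(\la)$ for some linear form $\kappa$.

Since $\la\star1=\la$ on both varieties, the diagonal matrix $\cA_\la-\cA'_\la$ multiplies the coordinate vector of $1$ by $\hbar\kappa(\la)$. No coordinate of this vector vanishes, so $\cA=\cA'+\hbar\kappa$. Thus $y\mapsto e^{2\pi i\hbar\kappa(\zeta)}y$ identifies the two connections. In particular the two arrangements coincide.

\emph{Step 3.} Lemma \ref{lem:split} and Step 2 of the proof of Theorem \ref{thm:asym} use only that $\theta$ separates the blocks, not that it is ample. So we may use one $\theta$ there for both varieties. Adding a scalar to $\cB$ does not change $W$, so the subbundles $\cV_m$ over $\na_0+i\Lambda_\R$ are the same for $X$ and $X'$. By Theorem \ref{thm:asym}, the sections $\fs(S_p^\na)$ with $\mu_p=m$ span $\cV_m$, and so do the sections $\fs'(S_p'^{\,\na})$ with $\mu_p=m$. Letting $\sigma$ vary over the general cocharacters in $\fC$, as in \S\ref{sec:rankone}, proves the theorem.
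\end{proof}

\section{Appendix: The example of $T^*\PP^1$}

Let $r\prec p$ be the two fixed points. We do not double $\sigma$ here, so the tangent weights are $x,\hbar-x$ at $p$ and $-x,\hbar+x$ at $r$. Linearize $\la=\cO(1)$ so that $\la|_r=0$ and $\la|_p=x$. In the order $(r,p)$,
\[
\cA_\la=\begin{pmatrix}0&\hbar\\0&x\end{pmatrix}+\frac{\hbar z}{1-z}\begin{pmatrix}-1&1\\1&-1\end{pmatrix},\qquad
\Omega=\begin{pmatrix}1&-1\\-1&1\end{pmatrix},
\]
and the walls are the integers. Put $f=q^{1/2}-q^{-1/2}$, $\na=(-1,0)$ and $\na'=(0,1)$. Definition \ref{def:stab} gives
\[
S_r|_r=e^{-\pi ix}-e^{\pi ix},\qquad S_p^\na|_r=fe^{\pi ix},\qquad S_p^{\na'}|_r=fe^{-\pi ix}.
\]
Hence $\rho_{rp}=2\pi i/(1-e^{2\pi ix})$ on $\na'$, and $c_{rp}=1$ on $\Z$, in agreement with Theorem \ref{thm:formula}. Moreover,
\[
R_+=\begin{pmatrix}1&-f\\0&1\end{pmatrix},\qquad R_-=\begin{pmatrix}1&0\\-f&1\end{pmatrix},\qquad D=q^{-1}.
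\]
Theorem \ref{thm:B} gives $M=\mathsf T^2$ with
\[
\mathsf T=q^{-1/2}\begin{pmatrix}f&1\\1&0\end{pmatrix}=q^{-1/2}R_+^{-1}\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
This matrix satisfies the Hecke relation $(\mathsf T-1)(\mathsf T+q^{-1})=0$. It sends $S^\na_+$ to $q^{-1/2}S_+^{\na'}$ with the two labels exchanged, which is the rank one case of \cite[Theorem 1.1]{SZZ} in our normalization.

\begin{thebibliography}{CCCL}

\bibitem[AGV]{AGV} D. Abramovich, T. Graber, A. Vistoli, \emph{Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. 130 (2008).

\bibitem[AO]{AO} M. Aganagic, A. Okounkov, \emph{Elliptic stable envelopes}, J. Amer. Math. Soc. 34 (2021).

\bibitem[BO]{BO} R. Bezrukavnikov, A. Okounkov, \emph{Monodromy and derived equivalences}, announced work; see the lecture PIRSA:22060008 (2022).

\bibitem[BMO]{BMO} A. Braverman, D. Maulik, A. Okounkov, \emph{Quantum cohomology of the Springer resolution}, Adv. Math. 227 (2011).

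\bibitem[BPW]{BPW} T. Braden, N. Proudfoot, B. Webster, \emph{Quantizations of conical symplectic resolutions I}, Ast\'erisque 384 (2016).

\bibitem[CCCL]{CCCL} K. F. Chan, K. Chan, C. H. Chow, C. H. E. Lam, \emph{Iwahori--Coulomb branches, stable envelopes, and quantum cohomology of cotangent bundles of flag varieties}, arXiv:2601.19691.

\bibitem[Co]{Co} W. A. Coppel, \emph{Dichotomies in stability theory}, Lecture Notes in Math. 629, Springer, 1978.

\bibitem[DGS]{DGS} G. Dobrovolska, E. Gorsky, A. Smirnov, \emph{$q$-Mullineux involution from quantum monodromy}, arXiv:2612.17214.

\bibitem[GP]{GP} T. Graber, R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem[I09]{I09} H. Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. 222 (2009).

\bibitem[I17]{I17} H. Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).

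\bibitem[KW]{KW} J. Koncki, A. Weber, \emph{Hecke algebra action on twisted motivic Chern classes and K-theoretic stable envelopes}, arXiv:2301.12746.

\bibitem[MO]{MO} D. Maulik, A. Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).

\bibitem[Na1]{Na1} Y. Namikawa, \emph{Poisson deformations of affine symplectic varieties, II}, Kyoto J. Math. 50 (2010).

\bibitem[Na2]{Na2} Y. Namikawa, \emph{Poisson deformations and birational geometry}, J. Math. Sci. Univ. Tokyo 22 (2015).

\bibitem[O15]{O15} A. Okounkov, \emph{Enumerative geometry and geometric representation theory}, arXiv:1701.00713.

\bibitem[O18]{O18} A. Okounkov, \emph{On the crossroads of enumerative geometry and geometric representation theory}, arXiv:1801.09818.

\bibitem[O21]{O21} A. Okounkov, \emph{Inductive construction of stable envelopes}, Lett. Math. Phys. 111 (2021).

\bibitem[OP1]{OP1} A. Okounkov, R. Pandharipande, \emph{Quantum cohomology of the Hilbert scheme of points in the plane}, Invent. Math. 179 (2010).

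\bibitem[OP2]{OP2} A. Okounkov, R. Pandharipande, \emph{The quantum differential equation of the Hilbert scheme of points in the plane}, Transform. Groups 15 (2010).

\bibitem[OS]{OS} A. Okounkov, A. Smirnov, \emph{Quantum difference equation for Nakajima varieties}, Invent. Math. 229 (2022).

\bibitem[Sa]{Sa} M. Salvetti, \emph{Topology of the complement of real hyperplanes in $\C^N$}, Invent. Math. 88 (1987).

\bibitem[Sm]{Sm} A. Smirnov, \emph{Quantum differential and difference equations for $\mathrm{Hilb}^n(\C^2)$}, arXiv:2102.10726.

\bibitem[SZZ]{SZZ} C. Su, G. Zhao, C. Zhong, \emph{Wall-crossings and a categorification of $K$-theory stable bases of the Springer resolution}, Compos. Math. 157 (2021).

\bibitem[Zh]{Zh} T. Zhu, \emph{From quantum difference equation to Dubrovin connection of affine type $A$ quiver varieties}, arXiv:2405.02473; see also arXiv:2408.00615 and arXiv:2408.15560.

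\end{thebibliography}

\end{document}
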